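\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Exm}[Thm]{Example}
\newtheorem{ass}[Thm]{Assumption}
\newtheorem{no}[Thm]{Notations}
\numberwithin{equation}{section}

\newcommand{\Cs}{C$^\ast$}
\newcommand{\Cf}{\mathrm{C}^\ast}
\newcommand{\Cr}{\mathrm{C}^\ast_{\mathrm r}}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\IB}{\mathbb B}
\newcommand{\IC}{\mathbb C}
\newcommand{\IK}{\mathbb K}
\newcommand{\IR}{\mathbb R}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
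\newcommand{\wh}{\widehat}
\newcommand{\ip}[1]{\langle #1\rangle}

\title[The Cuntz--Germain conjecture]{Full crossed products and the Cuntz--Germain conjecture for amalgamated free products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We disprove the Cuntz--Germain conjecture on the KK-theory of full amalgamated free products, as well as its E-theoretic version.
It fails for $\cO_2\ast_{\Cr(\Gamma)}\cO_2$ whenever $\Gamma$ is an infinite hyperbolic group with property (T).
We also construct an inclusion $B\subset A$ such that $A$ and $A\ast_B A$ are contractible while $B$ is not KK-contractible, so that no choice of maps gives the predicted exact sequences.

We then prove a corrected Mayer--Vietoris sequence, valid for all unital inclusions of separable \Cs-algebras.
For nuclear factors, we show that K-nuclearity of the amalgam is necessary for the conjecture in KK-theory and sufficient for it in E-theory.
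\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Cuntz \cite{Cu} computed the K-theory of a full amalgamated free product $A_1\ast_B A_2$ when $B$ is a retract of both factors, and predicted that the resulting Mayer--Vietoris sequence exists in general.
Germain \cite{Ge1}, \cite{Ge2} recast the prediction as a statement about one map: a canonical $\ast$-homomorphism from a mapping cone to the suspension of $A_1\ast_B A_2$ should be a KK-equivalence.
This would give six-term exact sequences in both variables of KK-theory.
We call this statement, for arbitrary inclusions of separable \Cs-algebras, the \emph{Cuntz--Germain conjecture}.
(For its history and the varying generality in which it was posed, see the introduction of \cite{Th}.)

Following the work of Cuntz, Germain, and Thomsen \cite{Th}, Fima and Germain \cite{FG} proved the conjecture whenever both inclusions admit conditional expectations.
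Thomsen also obtained the sequences in E-theory when there are completely positive contractions $A_k\to B$ converging pointwise to the identity on $B$.
This covers all nuclear $B$.
To our knowledge, the general case has remained open.

In this paper, we show that the conjecture is false, both in KK-theory and in E-theory (Theorem \ref{Thm:counter}).
One can take $A_1=A_2=\cO_2$ and $B$ a reduced group \Cs-algebra.
The failure is not a defect of Germain's map: in a second example, the two factors and the free product are contractible, while the amalgam has nonzero KK-theory (Theorem \ref{Thm:contractible}).

The idea comes from the counterexamples of Mukohara and Suzuki to the full Hao--Ng isomorphism (\cite{MS}, Section 7).
They start from an inner action, for which the full crossed product is a maximal tensor product, and pass to a larger algebra on which the action is amenable.
The full crossed product functor turns this inclusion into a non-injective map, so that a universal construction sees only a proper quotient of the expected coefficient algebra.
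We apply the same mechanism to the amalgam $B$.
Because the action is inner, the crossed product functor preserves non-equivariant KK-equivalences, and this makes the loss of injectivity an obstruction to the conjecture.
To detect the loss in K-theory, we use a Kazhdan projection, following Skandalis \cite{Sk}, together with a theorem of Lafforgue \cite{La}.

We also determine what is true in place of the conjecture.
For every pair of unital inclusions, the Mayer--Vietoris sequences hold once $B$, $A_1$, $A_2$ are replaced by certain universal enlargements (Theorem \ref{Thm:MV}).
When $A_1=A_2$, only $B$ has to be changed.
We then use Kasparov's stabilization and absorption theorems to compare an algebra with its enlargement.
For nuclear $A_1$ and $A_2$, this shows that the conjecture is governed by K-nuclearity of $B$ (Theorem \ref{Thm:nuclear}).
In particular we obtain the original sequence of Cuntz in cases where even approximate conditional expectations do not exist.
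We do not decide whether that sequence, which involves K-groups only, is exact for all inclusions; see Remark \ref{Rem:K}.

\begin{ass}
Outside Section \ref{section:contractible}, $B\subset A_1$ and $B\subset A_2$ are unital inclusions of separable \Cs-algebras, and $P:=A_1\ast_B A_2$ is their full amalgamated free product.
The canonical maps $A_k\to P$ are injective \cite{Pe}, and we treat them as inclusions.
No conditional expectation is assumed to exist.
\end{ass}

We refer to \cite{BO} for completely positive maps and tensor products, and to \cite{Bl}, \cite{HG} for KK-theory and E-theory.
We use the following standard facts about separable \Cs-algebras.
\begin{itemize}
\item A KK-equivalence is an E-equivalence. A $\ast$-homomorphism is an E-equivalence exactly when its mapping cone is E-contractible.
\item If $\varphi$ is an E-equivalence, then $\varphi\otimes_{\max}\id_D$ is bijective on K-theory for every separable $D$.
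\item An extension of $C$ by $\IK\otimes N$ has a class in $\E^1(C,N)$. It is natural in both variables, depends only on the homotopy class of the Busby invariant, and comes from the usual KK-class when the extension is semisplit.
\end{itemize}

\begin{no}
The following conventions are in force.
\begin{itemize}
\item ``Ucp'' stands for unital completely positive.
\item Put $SC:=C_0((-1,1),C)$. The unitization of $C$ is denoted by $C^\sim$.
\item $\IB(\cH)$ and $\IK(\cH)$ are the adjointable and the compact operators on a Hilbert \Cs-module $\cH$.
\item $\rtimes$ is the full crossed product and $\rtimes_{\rm r}$ is the reduced one.
\item An \emph{algebra under $B$} is a unital separable \Cs-algebra $C$ with a fixed unital $\ast$-homomorphism $B\to C$, which we omit from the notation.
\item A \Cs-algebra is \emph{contractible} if its identity map is homotopic to zero.
\end{itemize}
\end{no}

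\section{Counterexamples to the Cuntz--Germain conjecture}\label{section:counter}
In this section we state the conjecture precisely and disprove it.

\begin{Def}\label{Def:Germain}
Let $M$ be the \Cs-algebra of triples $(f_1,f_2,b)$ with $f_k\in C_0([0,1),A_k)$, $b\in B$, and $f_1(0)=f_2(0)=b$.
The \emph{Germain map} $\Phi\colon M\to SP$ is given by
\[
\Phi(f_1,f_2,b)(t):=\begin{cases} f_1(-t) & \text{if } t\leq 0,\\ f_2(t) & \text{if } t\geq 0.\end{cases}
\]
\end{Def}

There is a semisplit extension
\begin{equation}\label{eq:M}
0\to SA_1\oplus SA_2\to M\to B\to 0.
\end{equation}
The conjecture asserts that $\Phi$ is a KK-equivalence.
When this holds, (\ref{eq:M}) gives, for every separable $D$, the exact sequences
\begin{gather}
\KK^i(D,B)\to\bigoplus_{k}\KK^i(D,A_k)\to\KK^i(D,P)\xrightarrow{\partial}\KK^{i+1}(D,B)\to\cdots,\label{eq:cov}\\
\KK^i(P,D)\to\bigoplus_{k}\KK^i(A_k,D)\to\KK^i(B,D)\xrightarrow{\partial}\KK^{i+1}(P,D)\to\cdots.\label{eq:contra}
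\end{gather}
Here $i\in\IZ/2$, and the maps other than $\partial$ are the usual sums and differences of the maps induced by the inclusions.
If $\Phi$ is only an E-equivalence, one has the same sequences in E-theory.

For the rest of this section, let $\Gamma$ be an infinite hyperbolic group with property (T), for instance a cocompact lattice in $\mathrm{Sp}(n,1)$ with $n\geq2$.
Put $B:=\Cr(\Gamma)$.
On every algebra $C$ under $B$, let $\Gamma$ act by the inner automorphisms $\mathrm{Ad}(\lambda_g)$.
We then have an identification, natural in $C$,
\begin{equation}\label{eq:inner}
C\rtimes\Gamma=C\otimes_{\max}\Cf(\Gamma).
\end{equation}
Under it, the implementing unitary of $g\in\Gamma$ is $\lambda_g\otimes u_g$, where $u$ is the universal representation.
Likewise $C\rtimes_{\rm r}\Gamma=C\otimes_{\min}\Cr(\Gamma)$.

Let $p_C\in C\rtimes\Gamma$ be the image of the Kazhdan projection of $\Cf(\Gamma)$ under the implementing representation.
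In each covariant representation, $p_C$ acts as the projection onto the $\Gamma$-invariant vectors.
The canonical map $B\rtimes\Gamma\to C\rtimes\Gamma$ sends $p_B$ to $p_C$.

\begin{Lem}\label{Lem:vanish}
One has $p_C=0$ if and only if $C$ has no $\Gamma$-invariant state.
These conditions hold when $C$ is nuclear.
\end{Lem}
\begin{proof}
An invariant unit vector in a covariant representation defines an invariant state.
Conversely, the GNS representation of an invariant state is covariant and has an invariant unit vector.
This proves the equivalence.

By Fell's absorption principle, $\lambda\otimes u$ is a multiple of $\lambda$.
As $\Gamma$ is infinite, it has no nonzero invariant vector.
Hence $p_B$ vanishes in $B\otimes_{\min}\Cf(\Gamma)$, and so $p_C$ vanishes in $C\otimes_{\min}\Cf(\Gamma)$.
For nuclear $C$, this algebra is $C\rtimes\Gamma$.
\end{proof}

The following argument is that of Skandalis \cite{Sk}, supplemented by \cite{La}.

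\begin{Prop}\label{Prop:Kazhdan}
The class $[p_B]\in\K_0(B\rtimes\Gamma)$ is nonzero.
\end{Prop}
\begin{proof}
Let $J$ be the kernel of $B\rtimes\Gamma\to B\rtimes_{\rm r}\Gamma$.
The proof of Lemma \ref{Lem:vanish} shows that $p_B\in J$.

Let $\rho$ be the right regular representation, and define
$\pi\colon B\rtimes\Gamma\to\IB(\ell^2(\Gamma))$ by $\pi(b\otimes u_g):=b\rho_g$.
Hyperbolic groups have the Akemann--Ostrand property (\cite{BO}, Section 5.3).
That is, modulo compact operators, $\pi$ factors through $B\otimes_{\min}\Cr(\Gamma)$.
Hence $\pi(J)\subset\IK(\ell^2(\Gamma))$.
The projection $\pi(p_B)$ is nonzero, because $\delta_e$ is fixed by every $\lambda_g\rho_g$.
Its rank shows that $[p_B]\neq0$ in $\K_0(J)$.

By \cite{La}, the Baum--Connes assembly map of $\Gamma$ with coefficients in $B$ is surjective onto $\K_\ast(B\rtimes_{\rm r}\Gamma)$.
This map factors through $\K_\ast(B\rtimes\Gamma)$.
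Therefore the index map $\K_1(B\rtimes_{\rm r}\Gamma)\to\K_0(J)$ is zero, and $\K_0(J)\to\K_0(B\rtimes\Gamma)$ is injective.
\end{proof}

\begin{Thm}\label{Thm:counter}
Let $B=\Cr(\Gamma)\subset A_1,A_2$ be unital inclusions such that neither $A_1$ nor $A_2$ has a $\Gamma$-invariant state.
This holds in particular when $A_1$ and $A_2$ are nuclear.
Then the Germain map is not an E-equivalence, and hence not a KK-equivalence.
\end{Thm}
\begin{proof}
Put $D:=\Cf(\Gamma)$.
The functor $-\otimes_{\max}D$ is exact.
By (\ref{eq:M}), (\ref{eq:inner}), and the five lemma, it identifies $M\otimes_{\max}D$ with the algebra of triples $(f_1,f_2,x)$ such that
\[
f_k\in C_0([0,1),A_k\rtimes\Gamma),\qquad x\in B\rtimes\Gamma,
\]
and $f_k(0)$ is the image of $x$ in $A_k\rtimes\Gamma$.
The map $\Phi\otimes_{\max}\id_D$ is again given by the formula in Definition \ref{Def:Germain}.

By Lemma \ref{Lem:vanish}, $p_B$ is sent to zero in both $A_1\rtimes\Gamma$ and $A_2\rtimes\Gamma$.
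Thus $(0,0,p_B)$ is a projection in $M\otimes_{\max}D$, and $\Phi\otimes_{\max}\id_D$ annihilates it.
Its $\K_0$-class is nonzero, since it is mapped to $[p_B]\in\K_0(B\rtimes\Gamma)$.
So $\Phi\otimes_{\max}\id_D$ is not injective on $\K_0$, and $\Phi$ cannot be an E-equivalence.
\end{proof}

\begin{Exm}\label{Exm:O2}
The crossed product $C(\partial\Gamma)\rtimes\Gamma$ by the action on the Gromov boundary is nuclear and contains $B$ (\cite{BO}, Section 5.3).
In particular $B$ is exact, so it also embeds unitally into $\cO_2$ \cite{KP}.
Theorem \ref{Thm:counter} applies when each $A_k$ is one of these two algebras.
\end{Exm}

\section{Completely positive hulls and a corrected Mayer--Vietoris sequence}\label{section:hull}
We return to arbitrary unital inclusions $B\subset A_1,A_2$.
In this section we adjoin conditional expectations freely, and show that this does not change the homotopy type of $P$.
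The construction is a relative version of the universal \Cs-algebra of an operator system due to Kirchberg and Wassermann \cite{KW}.

\begin{Def}
Let $C$ be an algebra under $B$.
An \emph{admissible pair} for $C$ in a unital \Cs-algebra $N$ consists of a unital $\ast$-homomorphism $\varphi\colon C\to N$ and a ucp map $L\colon P\to N$ which agree on $B$.
The \emph{hull} $\wh C$ is the unital \Cs-algebra generated by a universal admissible pair
\[
\kappa_C\colon C\to\wh C,\qquad L_C\colon P\to\wh C.
\]
\end{Def}

To construct $\wh C$, take the direct sum of representatives of all admissible pairs on separable Hilbert spaces.
The hull is separable, and unital $\ast$-homomorphisms $\wh C\to N$ correspond bijectively to admissible pairs in $N$.
By Arveson's extension theorem, every unital representation of $C$ on a Hilbert space belongs to an admissible pair.
Hence $\kappa_C$ is injective.
A unital $\ast$-homomorphism $C\to C'$ under $B$ induces a map $\wh C\to\wh{C'}$ compatible with the universal pairs.
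Note that $\wh B$ is generated by $L_B(P)$.

The hull is useful because the ucp maps in question form a convex set.

\begin{Lem}\label{Lem:convex}
Let $C$ be an algebra under $B$.
\begin{enumerate}\upshape
\item Two unital $\ast$-homomorphisms $\psi_0,\psi_1\colon\wh C\to N$ with $\psi_0\kappa_C=\psi_1\kappa_C$ are connected by a homotopy which is constant on $\kappa_C(C)$.
\item If the map $B\to C$ extends to a ucp map $P\to C$, then $\kappa_C$ has a left inverse $r$ such that $\kappa_C r$ is homotopic to the identity relative to $\kappa_C(C)$.
In particular $\kappa_C$ is a homotopy equivalence.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) The constant path $\psi_0\kappa_C$ and the path $t\mapsto(1-t)\psi_0L_C+t\psi_1L_C$ form an admissible pair in $C([0,1],N)$.

(2) The identity of $C$ and the given ucp map form an admissible pair, which defines $r\colon\wh C\to C$.
Apply (1) to $\id_{\wh C}$ and $\kappa_Cr$.
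\end{proof}

\begin{Lem}\label{Lem:expectation}
The canonical maps $\wh B\to\wh A_k$ are injective and admit conditional expectations.
Moreover $\wh A_1\ast_{\wh B}\wh A_2=\wh P$.
\end{Lem}
\begin{proof}
We construct a ucp left inverse of the canonical map $j\colon\wh B\to\wh P$.
Since $j$ factors through each $\wh A_k$, this gives the first assertion.

Let $(\cH,\pi,\xi)$ be the Stinespring dilation of $L_B$.
Thus $\cH$ is a Hilbert $\wh B$-module, $\pi\colon P\to\IB(\cH)$ is a unital $\ast$-homomorphism, and
\[
\ip{\xi,\pi(x)\xi}=L_B(x)\quad\text{for }x\in P.
\]
In particular $\ip{\xi,\xi}=1$, so that $e\colon\eta\mapsto\xi\ip{\xi,\eta}$ is a projection.
As $L_B$ is multiplicative on $B$, expanding the inner product of $\pi(b)\xi-\xi L_B(b)$ with itself gives $\pi(b)\xi=\xi L_B(b)$ for $b\in B$.
Applying this to $b$ and $b^\ast$, we see that $e$ commutes with $\pi(B)$.
Consequently the ucp map
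\[
L(x):=e\pi(x)e+(1-e)\pi(x)(1-e)
\]
agrees with $\pi$ on $B$.
The admissible pair $(\pi,L)$ defines a $\ast$-homomorphism $\Pi\colon\wh P\to\IB(\cH)$.

For $x\in P$ we have $\Pi(j(L_B(x)))\xi=L(x)\xi=\xi L_B(x)$.
The elements $y\in\wh B$ with $\Pi(j(y))\xi=\xi y$ form a closed subalgebra.
It contains the self-adjoint generating set $L_B(P)$, and so equals $\wh B$.
Hence $z\mapsto\ip{\xi,\Pi(z)\xi}$ is a ucp left inverse of $j$.

Finally, a unital $\ast$-homomorphism on $\wh A_1\ast_{\wh B}\wh A_2$ amounts to admissible pairs $(\varphi_1,L)$ for $A_1$ and $(\varphi_2,L)$ for $A_2$ with the same $L$.
Then $\varphi_1$ and $\varphi_2$ agree on $B$, so these data are the same as an admissible pair for $P$.
\end{proof}

We rely on the following result, in which the expectations need not be faithful in any sense.

\begin{Thm}[Fima--Germain \cite{FG}]\label{Thm:FG}
If both unital inclusions admit conditional expectations, then the Germain map is a KK-equivalence.
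\end{Thm}

Let $\wh\Phi\colon\wh M\to S\wh P$ be the Germain map of $\wh B\subset\wh A_1,\wh A_2$.
The maps $\kappa_B$, $\kappa_{A_1}$, $\kappa_{A_2}$ induce a $\ast$-homomorphism $\kappa_M\colon M\to\wh M$.

\begin{Thm}\label{Thm:MV}
For all unital inclusions $B\subset A_1,A_2$, the following statements hold.
\begin{enumerate}\upshape
\item The sequences $(\ref{eq:cov})$ and $(\ref{eq:contra})$ are exact after replacing $B$, $A_1$, $A_2$ by $\wh B$, $\wh A_1$, $\wh A_2$ and leaving $P$ unchanged.
\item Assume that $\kappa_{A_1}$ and $\kappa_{A_2}$ are KK-equivalences. Then $\Phi$ is a KK-equivalence if and only if $\kappa_B$ is. The same is true for E-equivalences.
\end{enumerate}
\end{Thm}
\begin{proof}
By Lemma \ref{Lem:expectation} and Theorem \ref{Thm:FG}, $\wh\Phi$ is a KK-equivalence.
By Lemma \ref{Lem:convex} (2), applied to $\id_P$, the map $\kappa_P\colon P\to\wh P$ is a homotopy equivalence.
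This proves (1).

Since $\wh\Phi\circ\kappa_M=S\kappa_P\circ\Phi$, the map $\Phi$ is an equivalence in either theory exactly when $\kappa_M$ is.
Now $\kappa_M$ is the middle term of a morphism from (\ref{eq:M}) to the corresponding semisplit extension for the hulls.
Thus (2) follows from the five lemma.
\end{proof}

\begin{Cor}\label{Cor:double}
Let $B\subset A$ be a unital inclusion and put $P=A\ast_BA$.
Then $(\ref{eq:cov})$ and $(\ref{eq:contra})$ are exact after replacing only $B$ by $\wh B$.
The conjecture holds for $P$ if and only if $\kappa_B\colon B\to\wh B$ is a KK-equivalence.
\end{Cor}
\begin{proof}
The folding map $P\to A$ is the identity on $B$.
By Lemma \ref{Lem:convex} (2), $\kappa_A$ is a homotopy equivalence.
Now apply Theorem \ref{Thm:MV}.
\end{proof}

\begin{Rem}
In Corollary \ref{Cor:double}, one may define $\wh B$ by using ucp maps on $A$ in place of $P$.
Indeed, the inclusion $A\to P$ and the folding map induce $\ast$-homomorphisms between the two versions which fix $B$.
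They are mutually inverse up to homotopy, by the proof of Lemma \ref{Lem:convex} (1).
Thus the correction term can be described without reference to the free product.
\end{Rem}

\section{Contractible amalgamated free products}\label{section:contractible}
Theorem \ref{Thm:counter} leaves open the possibility that the sequences exist with boundary maps unrelated to $\Phi$.
Here we rule this out.
In this section we allow non-unital algebras, and the amalgamated free product means the pushout in the category of \Cs-algebras.
Theorem \ref{Thm:FG} is not used.

\begin{Thm}\label{Thm:contractible}
There is an inclusion $B_0\subset A_0$ of separable \Cs-algebras such that $A_0$ and $A_0\ast_{B_0}A_0$ are contractible, while $\KK(B_0,B_0)$ and $\E(B_0,B_0)$ are nonzero.
\end{Thm}
\begin{proof}
Let $B=\Cr(\Gamma)\subset A=\cO_2$ be as in Example \ref{Exm:O2}, and put $P:=A\ast_BA$.
For $C\in\{B,A,P\}$, consider the mapping cone of $\kappa_C$:
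\[
Z(C):=\{(c,f)\in C\oplus C_0([0,1),\wh C): f(0)=\kappa_C(c)\}.
\]
By Lemma \ref{Lem:expectation}, we have an inclusion $B_0:=Z(B)\subset A_0:=Z(A)$.

We first show that $B_0$ is not E-contractible.
The map $L_B$ is multiplicative on $B$, so it is a $B$-bimodule map and is therefore $\Gamma$-equivariant.
A $\Gamma$-invariant state on $\wh B$ would thus give one on the nuclear algebra $A$, which is impossible by Lemma \ref{Lem:vanish}.
Hence $p_{\wh B}=0$.
By Proposition \ref{Prop:Kazhdan}, the map $\kappa_B\otimes_{\max}\id_{\Cf(\Gamma)}$ is not injective on $\K_0$.
So $\kappa_B$ is not an E-equivalence.
This means that the identity of $B_0$ is nonzero in E-theory, and hence also in KK-theory.

We next show that $Z(C)$ is contractible for $C=A$ and $C=P$.
In both cases Lemma \ref{Lem:convex} (2) gives a left inverse $r$ of $\kappa_C$ and a homotopy $(h_s)_{s\in[0,1]}$ from $\id_{\wh C}$ to $\kappa_Cr$ with $h_s\kappa_C=\kappa_C$.
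The maps $(c,f)\mapsto(c,h_s\circ f)$ connect the identity of $Z(C)$ to the composite
\[
(c,f)\mapsto r\circ f\mapsto\bigl(r(f(0)),\,\kappa_C\circ r\circ f\bigr).
\]
This composite factors through the contractible algebra $C_0([0,1),C)$.

It remains to prove that the canonical map
\[
\Psi\colon Q:=Z(A)\ast_{Z(B)}Z(A)\to Z(P)
\]
is an isomorphism.
By Lemma \ref{Lem:expectation}, the two copies of $C_0((0,1),\wh A)$ generate the ideal $C_0((0,1),\wh P)$ of $Z(P)$.
The two copies of $Z(A)$ also generate the quotient $P$.
Hence $\Psi$ is surjective.

For injectivity, define surjections $e_0\colon Z(C)\to C$ and $e_t\colon Z(C)\to\wh C$, $0<t<1$, by
\[
e_0(c,f):=c,\qquad e_t(c,f):=f(t).
\]
The algebra $C_0([0,1))$ embeds into the center of $Z(C)$ by $g\mapsto(g(0)1,g1)$, and it contains an approximate unit of $Z(C)$.
For every $t\in[0,1)$, the kernel of $e_t$ is the ideal generated by those $g$ with $g(t)=0$.
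Since $C_0([0,1))$ lies in $Z(B)$, it is central in $Q$ and contains an approximate unit of $Q$.

Let $\pi$ be an irreducible representation of $Q$.
On $C_0([0,1))$ it is the evaluation at some point $t$.
Its restrictions to the two copies of $Z(A)$ therefore factor through $e_t$.
The resulting unital representations of $e_t(Z(A))$ agree on $e_t(Z(B))$.
They define a representation of $P$ if $t=0$, and of $\wh P$ if $t>0$, by Lemma \ref{Lem:expectation}.
In both cases $\pi$ factors through $e_t\circ\Psi$.
Thus $\Psi$ is injective.
\end{proof}

For $D=B_0$, all terms of (\ref{eq:cov}) and (\ref{eq:contra}) in this example vanish except those involving the amalgam, and the latter are nonzero in degree zero.
So no maps whatsoever make these sequences exact.
There is also a unital form.

\begin{Cor}
Consider the unital inclusions $B_0^\sim\subset A_0^\sim$ and $D=B_0$.
No choice of the maps $\partial$ makes $(\ref{eq:cov})$ or $(\ref{eq:contra})$ exact, either in KK-theory or in E-theory.
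\end{Cor}
\begin{proof}
The free product is $(A_0\ast_{B_0}A_0)^\sim$.
Both it and $A_0^\sim$ are homotopy equivalent to $\IC$ through the unital inclusion of $\IC$.
Hence the map into $\KK^i(D,P)$ in (\ref{eq:cov}) is surjective for both $i$, and the map out of $\KK^i(P,D)$ in (\ref{eq:contra}) is injective for both $i$.
Exactness would force $\partial=0$.

In (\ref{eq:cov}), the map $\KK(D,B_0^\sim)\to\KK(D,A_0^\sim)^{\oplus2}$ would then be injective.
But it annihilates the nonzero direct summand $\KK(D,B_0)$.
In (\ref{eq:contra}), the map $\KK(A_0^\sim,D)^{\oplus2}\to\KK(B_0^\sim,D)$ would be surjective.
But its composite with the surjection onto $\KK(B_0,D)\neq0$ vanishes.
The same argument works in E-theory.
\end{proof}

\section{Stabilization and free products of nuclear \Cs-algebras}\label{section:nuclear}
In this section we identify the obstruction when $A_1$ and $A_2$ are nuclear.
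As in Section 2 of \cite{MS}, we use stabilization to trade an arbitrary Hilbert module for the standard one.
Modulo compact operators, the left action then becomes a scalar representation, and scalar representations extend to the hull.
Absorbing representations were first applied to the conjecture by Thomsen \cite{Th}.

We recall some notions from \cite{Sk}.
A representation $\varphi$ of $C$ on a Hilbert $N$-module $\cH$ is \emph{weakly nuclear} if the maps
\[
C\to M_n(N),\qquad c\mapsto\bigl(\ip{\xi_i,\varphi(c)\xi_j}\bigr)_{i,j}
\]
are nuclear for all $\xi_1,\dots,\xi_n\in\cH$.
A Kasparov cycle is \emph{nuclear} if its representation is weakly nuclear.
A separable \Cs-algebra $C$ is \emph{K-nuclear} if $1_C\in\KK(C,C)$ is the class of a nuclear cycle.
By Section 3 of \cite{Sk}, this holds whenever $C$ is KK-equivalent to a nuclear algebra.
Moreover, if two terms of a semisplit extension are K-nuclear, so is the third.

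The next result reduces to Kasparov's stabilization theorem when $C=\IC$.

\begin{Thm}[Kasparov \cite{Ka}, Skandalis \cite{Sk}; see also \cite{DE}]\label{Thm:absorb}
Let $C$ and $N$ be separable, with $C$ unital.
Let $\pi$ be a faithful unital representation of $C$ of infinite multiplicity on a separable Hilbert space $H$.
Let $\varphi$ be a unital weakly nuclear representation of $C$ on a countably generated Hilbert $N$-module $\cH$.
Then there is a unitary $U\colon\cH\oplus(H\otimes N)\to H\otimes N$ such that
\[
U\bigl(\varphi(c)\oplus(\pi(c)\otimes1)\bigr)U^\ast-\pi(c)\otimes1
\]
is compact for every $c\in C$.
\end{Thm}

\begin{Lem}\label{Lem:Theta}
Let $C$ be an algebra under $B$, and put $\kappa:=\kappa_C$.
To each nuclear Kasparov $C$-$N$-cycle $x$, with $N$ separable, one can assign an element $\Theta(x)\in\E(\wh C,N)$ with the following properties.
\begin{enumerate}\upshape
\item $\kappa^\ast\Theta(x)=[x]$ in $\E(C,N)$.
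\item $\Theta(x)$ depends only on the unitary equivalence class of $x$, and $\Theta(\theta_\ast x)=\theta_\ast\Theta(x)$ for every non-degenerate $\ast$-homomorphism $\theta\colon N\to N'$.
\item If $N$ is unital, $\psi\colon\wh C\to N$ is a unital $\ast$-homomorphism, and $\psi\kappa$ is nuclear, then $\Theta(N,\psi\kappa,0)=[\psi]$.
\end{enumerate}
\end{Lem}
\begin{proof}
Fix a faithful unital representation $\pi$ of $\wh C$ of infinite multiplicity on a separable Hilbert space $H$.
Write $x=(\cH,\varphi,F)$, with grading operator $\gamma$.
We compress to $\varphi(1)\cH$ and replace $F$ by its real part, so that $\varphi$ is unital and $F=F^\ast$.
These operations preserve nuclearity and the class of $x$, and they commute with push-forwards.

We first convert $x$ into an extension.
Put $N_1:=C_0(\IR,N)$ and $\cH_1:=C_0(\IR,\cH)$.
Let $\varphi_1$ be the pointwise action of $C$ on $\cH_1$, which is weakly nuclear, and set
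\[
F_1(t):=\frac{t\gamma+F}{\sqrt{1+t^2}}.
\]
Then $F_1$ is self-adjoint, and both $F_1^2-1$ and $[F_1,\varphi_1(c)]$ belong to $\IK(\cH_1)$.
Put
\[
\cK:=\cH_1\oplus(H\otimes N_1),\qquad\cQ:=\IB(\cK)/\IK(\cK).
\]
By the stabilization theorem, $\IK(\cK)\cong\IK\otimes N_1$.
Let $\dot\varphi\colon C\to\cQ$ be induced by $\varphi_1\oplus(\pi\kappa\otimes1)$, and let $q\in\cQ$ be the image of $\frac12(1+F_1)\oplus1$.
Then $q$ is a projection commuting with $\dot\varphi(C)$.
Hence
\[
\tau:=q\dot\varphi(\,\cdot\,)\colon C\to q\cQ q\subset\cQ
\]
is the Busby invariant of a semisplit extension.
By the usual description of the product with the Bott element, its class is the image of $[x]$ under the Bott isomorphism $\E(C,N)\cong\E^1(C,N_1)$.
(We fix the sign of the Bott isomorphism by this requirement.)

We next extend $\tau$ to the hull.
By Theorem \ref{Thm:absorb}, $\dot\varphi$ is unitarily equivalent to $\pi\kappa\otimes1$ modulo compact operators.
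So there is a unital $\ast$-homomorphism $\sigma\colon\wh C\to\cQ$ with $\sigma\kappa=\dot\varphi$.
The projection $q$ need not commute with the range of $\sigma$.
Nevertheless $q\,\sigma(L_C(\,\cdot\,))\,q$ is a ucp map $P\to q\cQ q$ which agrees with $\tau$ on $B$.
We thus obtain a unital $\ast$-homomorphism
\[
\wh\tau\colon\wh C\to q\cQ q\quad\text{with}\quad\wh\tau\kappa=\tau.
\]
By Lemma \ref{Lem:convex} (1), any two such maps are homotopic.
Hence the class of $\wh\tau$ in $\E^1(\wh C,N_1)$ depends only on $x$.
Let $\Theta(x)\in\E(\wh C,N)$ correspond to this class under the Bott isomorphism.

Property (1) and the first half of (2) are clear from the construction.
A non-degenerate $\theta$ induces a unital $\ast$-homomorphism between the algebras $\cQ$ of $x$ and of $\theta_\ast x$.
It carries $q$ and $\tau$ to their counterparts, and so it carries $\wh\tau$ to a possible choice of $\wh\tau$ for $\theta_\ast x$.
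The second half of (2) follows from the naturality of the class of an extension.

In the situation of (3), the operator $F_1$ is scalar-valued.
Therefore $q$ commutes with the image in $\cQ$ of $\psi_1\oplus(\pi\otimes1)$, where $\psi_1$ is the pointwise action of $\wh C$ on $N_1$ through $\psi$.
We may take $\wh\tau$ to be the compression of this representation by $q$.
This is the Busby invariant attached in the above way to the cycle $(N,\psi,0)$, which proves (3).
\end{proof}

\begin{Prop}\label{Prop:Eequiv}
Let $C$ be a K-nuclear algebra under $B$, and assume that $\kappa_C$ is a nuclear map.
Then $\kappa_C$ is an E-equivalence.
\end{Prop}
\begin{proof}
Put $\kappa:=\kappa_C$.
Choose a nuclear $C$-$C$-cycle $x$ with $[x]=1_C$.
By Lemma \ref{Lem:Theta} (1), we have $\kappa^\ast\Theta(x)=1_C$.

Choose a $C$-$C([0,1],C)$-cycle $w$ whose endpoints are $x$ and $(C,\id_C,0)$.
Let $w'$ be its push-forward along the nuclear map
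\[
\id\otimes\kappa\colon C([0,1],C)\to C([0,1],\wh C).
\]
The cycle $w'$ is nuclear.
Indeed, on finite sums of elementary tensors, its coefficient maps are completely positive maps which factor through matrix amplifications of $\id\otimes\kappa$, and such sums are dense.
The endpoints of $w'$ are $\kappa_\ast x$ and $(\wh C,\kappa,0)$.
The two evaluation maps $C([0,1],\wh C)\to\wh C$ have the same E-theory class.
Hence Lemma \ref{Lem:Theta} (2) and (3) give
\[
\kappa_\ast\Theta(x)=\Theta(\kappa_\ast x)=\Theta(\wh C,\kappa,0)=1_{\wh C}.
\]
Thus $\Theta(x)$ is inverse to $\kappa$.
\end{proof}

\begin{Thm}\label{Thm:nuclear}
Assume that $A_1$ and $A_2$ are nuclear.
\begin{enumerate}\upshape
\item If $B$ is K-nuclear, then the Germain map is an E-equivalence.
\item If the Germain map is a KK-equivalence, then $B$ is K-nuclear.
\end{enumerate}
\end{Thm}
\begin{proof}
(1) The maps $\kappa_{A_1}$ and $\kappa_{A_2}$ are nuclear because their domains are.
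The map $\kappa_B=L_B|_B$ is nuclear because it extends to a ucp map on $A_1$.
By Proposition \ref{Prop:Eequiv}, all three are E-equivalences.
Now apply Theorem \ref{Thm:MV} (2).

(2) We claim that $\Phi$ is a nuclear map.
Regard $M$ as a subalgebra of the nuclear algebra $R:=C_0([0,1),A_1)\oplus C_0([0,1),A_2)$.
For $\varepsilon>0$, choose a continuous function $\chi\colon(-1,1)\to[0,1]$ with $\chi(t)=1$ for $t\leq-\varepsilon$ and $\chi(t)=0$ for $t\geq\varepsilon$.
The formula
\[
\Phi_\varepsilon(f_1,f_2)(t):=\chi(t)f_1(\max\{-t,0\})+(1-\chi(t))f_2(\max\{t,0\})
\]
defines a completely positive contraction $R\to SP$.
On $M$, these maps converge pointwise to $\Phi$ as $\varepsilon\to0$.
This proves the claim.

Let $(\cH,\psi,F)$ represent the inverse of $\Phi$ in $\KK(SP,M)$.
Then $(\cH,\psi\Phi,F)$ represents $1_M$, and it is a nuclear cycle by the claim.
So $M$ is K-nuclear.
The extension (\ref{eq:M}) is semisplit and has a nuclear ideal, and therefore $B$ is K-nuclear.
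\end{proof}

\begin{Cor}\label{Cor:UCT}
Assume that $A_1$ and $A_2$ are nuclear and that $B$ satisfies the universal coefficient theorem.
Then there is a six-term exact sequence
\[
\K_i(B)\to\K_i(A_1)\oplus\K_i(A_2)\to\K_i(A_1\ast_BA_2)\to\K_{i+1}(B)\to\cdots.
\]
\end{Cor}
\begin{proof}
The algebra $B$ is KK-equivalent to a commutative one, so it is K-nuclear.
Apply Theorem \ref{Thm:nuclear} (1) and $\E^i(\IC,-)=\K_i$.
\end{proof}

\begin{Exm}
Let $n\geq2$, and take any two unital embeddings of $B=\Cr(\mathbb F_n)$ into $\cO_2$.
Recall that $B$ is KK-equivalent to $\IC\oplus C_0(\IR)^{\oplus n}$ (see \cite{Bl}).
Corollary \ref{Cor:UCT} gives
\[
\K_0(\cO_2\ast_B\cO_2)\cong\IZ^n,\qquad\K_1(\cO_2\ast_B\cO_2)\cong\IZ.
\]
The theorems of \cite{Th} and \cite{FG} quoted in the introduction do not apply here.
Indeed, completely positive contractions $\cO_2\to B$ converging to the identity on $B$ would force $B$ to be nuclear.
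\end{Exm}

\begin{Rem}\label{Rem:K}
Our counterexamples do not show that (\ref{eq:cov}) fails for the particular choice $D=\IC$.
By the proof of Theorem \ref{Thm:MV}, the Germain map of $A\ast_BA$ is bijective on K-groups if and only if $\kappa_B\colon B\to\wh B$ is.
We do not know whether this always holds, even for the inclusions in Example \ref{Exm:O2}.
We also do not know whether ``E-equivalence'' can be improved to ``KK-equivalence'' in Theorem \ref{Thm:nuclear} (1).
Our proof does not give this, because the extensions $\wh\tau$ in Lemma \ref{Lem:Theta} are not known to be semisplit.
\end{Rem}

\end{document}
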